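\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand\C{{\mathbb C}}
\renewcommand\P{{\mathbf P}}
\newcommand\E{{\mathbf E}}
\newcommand\eps{\varepsilon}
\newcommand\tr{\operatorname{tr}}
\renewcommand\Re{\operatorname{Re}}
\newcommand\F{{\mathcal F}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Universality without independence]{Random matrices:\\ Universality of local statistics without independence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_n$ be a random complex $n\times n$ matrix of bounded operator norm, with density $e^{-nV_n}$. We prove that if the Hessian of $V_n$ is bounded, then the eigenvalues near any point of the bulk converge, at the scale of their spacing, to the Ginibre point process. No independence, decay of correlations, invariance or convexity is assumed. The bulk is defined by a condition on the singular values at one fixed macroscopic scale.

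We also show that the density of eigenvalues near such a point is asymptotically the same at all scales between $n^{-1/2+\eps}$ and $o(1)$. As a corollary, when $X_n$ converges in $*$-moments, the empirical spectral distribution converges to the Brown measure, and the density of this measure is the intensity of the local limit.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local eigenvalue statistics}

Let $X_n$ be a random $n\times n$ complex matrix whose eigenvalues $\lambda_1,\dots,\lambda_n$ fill a bounded region of the plane. The empirical spectral distribution (ESD) $\frac1n\sum_j\delta_{\lambda_j}$ describes them at the macroscopic scale. This paper is about the scale $n^{-1/2}$, at which individual eigenvalues are visible.

The basic example is a matrix $Z$ with iid standard complex Gaussian entries. As its size tends to infinity, its eigenvalues converge to the \emph{Ginibre process} \cite{Gin}, the determinantal point process on $\C$ with kernel
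$$\frac1\pi\exp\Big(\zeta\bar\omega-\frac{|\zeta|^2}2-\frac{|\omega|^2}2\Big).$$
This process has intensity $1/\pi$. Convergence of point processes will always mean convergence in distribution in the vague topology.

\subsection{Universality}

Tao and Vu \cite{TV1} proved that the limiting ESD of a deterministic matrix plus an iid matrix depends only on the mean and variance of the entries, and deduced the circular law. At the microscopic scale one expects a much wider universality. The ESD changes from one model to another, but after rescaling by the local density, the Ginibre process should appear in every sufficiently generic complex ensemble.

For independent entries this is now well understood. Tao and Vu \cite{TV3} proved it when four moments match those of the Gaussian. The matching condition was removed at the edge by Cipolloni, Erd\H os and Schr\"oder \cite{CES}, and in the bulk by Maltsev and Osman \cite{MO}. Real matrices were treated by Dubova and Yang \cite{DY} and by Osman \cite{Os1}. Osman \cite{Os2} also handled sparse matrices and entries with $4+\eps$ moments. See \cite{Zh} for certain deformed Gaussian matrices and \cite{Han} for Gaussian block band matrices. The results of \cite{MO,DY,Os1,Os2} rest on an exact formula for a matrix with an independent Gaussian summand. One verifies laws for products of resolvents in order to analyse the formula, and then removes the Gaussian summand by exchanging one entry at a time.

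Much less is known when the entries are dependent. The ESD has been found for some models with decaying correlations \cite{AK} or with unitary invariance \cite{GKZ}. In the Hermitian setting, local universality is known for some special classes of dependent models, such as perturbative multi-matrix models \cite{FG} and polynomials in Wigner matrices \cite{GHW}.

Here we show that in the non-Hermitian setting, smoothness of the joint density of the entries is by itself enough. Write $\|\cdot\|$ for the operator norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm.

\begin{definition}[Smooth ensembles]\label{def:smooth}
Let $L,R\ge1$. A sequence of random complex $n\times n$ matrices $X_n$ is \emph{$(L,R)$-smooth} if $\P(\|X_n\|\le R)\to1$, and on the ball $\Omega=\{X:\|X\|\le R+1\}$ the law of $X_n$ has a density $e^{-nV_n}$, where $V_n$ is $C^2$ and
$$\Big|\frac{d^2}{ds^2}V_n(X+sH)\Big|_{s=0}\Big|\le L\|H\|_2^2\qquad(X\in\Omega,\ H\in M_n(\C)).$$
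\end{definition}

For the Gaussian matrix $Z/\sqrt n$, the potential is $\|X\|_2^2$ plus a constant. The Hessian condition also holds in each of the following cases.
\begin{itemize}
\item $\sqrt nX_n$ is Gaussian, with any mean and any covariance that is bounded from below as an operator.
\item The entries of $\sqrt nX_n$ form a continuous spin system on any graph of bounded degree, with potentials and interactions whose second derivatives are bounded. The temperature is arbitrary.
\item $V_n(X)=\Re\tr P(X,X^*,A_1,\dots,A_d)$ plus a constant, where $P$ is a fixed noncommutative polynomial and the $A_i$ are deterministic matrices of bounded norm.
\end{itemize}

To describe the bulk, put $\langle B\rangle=\frac1m\tr B$ for $B\in M_m(\C)$, and let
$$g_B(\eta):=\big\langle\eta(BB^*+\eta^2)^{-1}\big\rangle .$$
This measures the density of singular values of $B$ at the origin, at resolution $\eta$. As usual, $z$ is regarded as a bulk point if $g_{X_n-z}(\eta)$ stays away from zero for small $\eta$. For iid matrices these points form the open unit disk.

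\begin{theorem}[Local universality principle]\label{thm:main}
For all $L,R\ge1$ and $\gamma>0$ there is $\eta_*>0$ with the following property. Let $X_n$ be $(L,R)$-smooth and let $z_n\in\C$. Suppose that for one fixed $\eta\in(0,\eta_*]$,
\begin{equation}\label{bulk}
\P\big(g_{X_n-z_n}(\eta)\ge\gamma\big)\to1 .
\end{equation}
Let $N(r)$ be the number of eigenvalues within distance $r$ of $z_n$, and put $\rho_n:=N(n^{-1/4})/\sqrt n$. Then $\rho_n$ and $1/\rho_n$ are bounded in probability, and the following hold.
\begin{itemize}
\item[(i)] If $\eps>0$ is fixed and $n^{-1/2+\eps}\le r_n=o(1)$, then $N(r_n)/(n\rho_nr_n^2)\to1$ in probability.
\item[(ii)] The point process $\sum_{j=1}^n\delta_{\sqrt{n\rho_n}\,(\lambda_j-z_n)}$ converges to the Ginibre process.
\end{itemize}
\end{theorem}

The potentials $V_n$ for different $n$ need not be related, and the ESD need not converge. Since $\eta$ is fixed and $\|X_n\|$ is bounded, $g_{X_n-z_n}(\eta)$ can be approximated by the normalized trace of a fixed polynomial in $X_n-z_n$ and its adjoint. Thus finitely many $*$-moments are enough to certify the local statistics.

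\subsection{Consequences}

Let $x$ be an element of a von Neumann algebra with tracial state $\langle\cdot\rangle$, and define $g_x$ as above. The \emph{Brown measure} $\mu_x$ is $\frac1{4\pi}\Delta_z\langle\log((x-z)(x-z)^*)\rangle$.

\begin{corollary}[Brown measure and local intensity]\label{cor:brown}
Let $X_n$ be $(L,R)$-smooth, and suppose that its $*$-moments converge in probability to those of $x$. Then the ESD of $X_n$ converges in probability to $\mu_x$. If $\limsup_{\eta\to0}g_{x-z}(\eta)>0$, then
$$\rho(z):=\lim_{r\to0}r^{-2}\mu_x(\{w:|w-z|\le r\})$$
exists in $(0,\infty)$, and $\sum_j\delta_{\sqrt{n\rho(z)}\,(\lambda_j-z)}$ converges to the Ginibre process.
\end{corollary}

Near the Gaussian potential, the bulk condition can be checked once and for all.

\begin{corollary}[Arbitrary perturbations of the Gaussian potential]\label{cor:pert}
For all $\kappa,R>0$ there is $\eps>0$ such that the following holds. Let $X_n$ have density $e^{-nV_n}$ on $M_n(\C)$, where the Hessian of $V_n(X)-\|X\|_2^2$ has norm at most $\eps$ everywhere. Suppose that $M_n=\E X_n$ satisfies $\|M_n\|\le R$ and
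$$\big\langle((M_n-z_n)(M_n-z_n)^*+\kappa)^{-1}\big\rangle\ge1+\kappa .$$
Then the conclusions of Theorem \ref{thm:main} hold at $z_n$.
\end{corollary}

When $M_n=0$, this covers any given compact subset of the open unit disk. Note that $\eps$ does not tend to zero with $n$, so the law of $X_n$ may be at relative entropy of order $n^2$ from the Gaussian law.

\begin{remark}
We do not treat real matrices, discrete laws or the edge of the spectrum, and we prove convergence in distribution rather than convergence of correlation functions. We also leave open whether, in every smooth ensemble, all but a vanishing proportion of the eigenvalues lie in the bulk.
\end{remark}

\subsection{Notation}

Constants $C,c>0$, and those implied by $O(\cdot)$, $\lesssim$ and $\asymp$, may depend on $L,R,\gamma$ and on other parameters declared to be fixed. Singular values are listed in \emph{increasing} order, $\sigma_1\le\sigma_2\le\cdots$. For $B$ of full row rank, $B^+=B^*(BB^*)^{-1}$. We write
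$$\Phi_\eta(B):=\log\det(BB^*+\eta^2),$$
so that $\Phi_0(B)=\log|\det B|^2$. A standard Gaussian vector in $\C^N$ has density $\pi^{-N}e^{-|\xi|^2}$. Matrices are regarded as vectors with the norm $\|\cdot\|_2$.

\section{The pencil principle}

In general a smooth ensemble has no Gaussian summand, and its entries cannot be exchanged one at a time. We work instead with a class of laws that is stable under conditioning.

\begin{definition}
Let $0\le\alpha\le1/2$. A random vector $\xi\in\C^N$ is \emph{$\alpha$-Gaussian} if it has a density $\exp(-|\xi|^2-W(\xi))$ with $\nabla W$ being $2\alpha$-Lipschitz. A random $J\times J$ matrix $G$ is \emph{$\beta$-Ginibre} if it is $\beta^2$-Gaussian and $\|\E G\|\le\beta\sqrt J$.
\end{definition}

A $\beta$-Ginibre matrix is close to a standard Gaussian matrix in operator norm. However, it is far from one in total variation unless $\beta$ is very small in terms of $J$. The standard facts that we use about these laws are collected in Appendix \ref{app:A}.

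A \emph{pencil} is a holomorphic map $Y$ from a closed disk $\{|\zeta|\le R_0\}$ to $M_J(\C)$, with $Y(0)=0$ and $T:=Y'(0)\ne0$. We attach three numbers to it:
$$q:=\frac{\|T\|_2^2}J,\qquad p:=\sup_\zeta\frac{\|Y(\zeta)\|}{\sqrt J},\qquad e:=\sup_\zeta\frac{\|Y(\zeta)-\zeta T\|_2}{\|T\|_2}.$$

\begin{theorem}[Pencil principle]\label{thm:pencil}
Fix $D,R_1\ge1$. There is $R_0=R_0(D,R_1)$ such that the following holds for all small $\beta$. Let $G$ be a $\beta$-Ginibre $J\times J$ matrix. Let $Y$ be a deterministic pencil on $\{|\zeta|\le R_0\}$ with $p,e\le\beta$ and $J\le q\beta^{-D}$. Let $\zeta_j$ be the zeros of $\det(G+Y(\zeta))$ in $\{|\zeta|<R_1\}$.
\begin{itemize}
\item[(i)] Let $f$ be a fixed smooth function with compact support in $\{|\zeta|<R_1\}$. If $q\ge\beta^{-4}$, then with probability $1-O(\beta^{1/400})$,
$$\sum_jf(\zeta_j)=\frac q\pi\Big(\int f+O(\beta^{1/400})\Big).$$
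\item[(ii)] Along any sequence with $q=1$ and $\beta\to0$, the zeros $\zeta_j$ converge to the restriction of the Ginibre process to $\{|\zeta|<R_1\}$.
\end{itemize}
\end{theorem}

The next proposition produces such pencils from a smooth ensemble. In the setting of Theorem \ref{thm:main}, we condition $X_n$ to lie in $\Omega$, which changes its law by $o(1)$ in total variation. We put
$$X:=X_n-z_n,\qquad \mathcal E:=\{\|X_n\|\le R,\ g_X(\eta)\ge\gamma\},$$
so that $\P(\mathcal E)\to1$.

\begin{proposition}[Reduction to a pencil]\label{prop:red}
Suppose that $\eta_*$ is small enough. There is $t_1>0$ such that for each $t\in[n^{-1/100},t_1]$ one can construct, on an extension of the probability space, a $\sigma$-algebra $\F$, an event $\mathcal G\in\F$, an integer $J\le n$, a random $J\times J$ matrix $G$, and an $\F$-measurable pencil $Y$ on $\{|z|\le t^3\}$, with these properties.
\begin{itemize}
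\item[(a)] On $\mathcal G$, the matrix $G$ is $t^{1/20}$-Ginibre conditionally on $\F$, and
$$\sup_{|z|\le t^3}\|Y(z)\|\le\sqrt J,\qquad \rho^{(t)}:=\frac{\|Y'(0)\|_2^2}{nJ}\ge t^2 .$$
\item[(b)] On $\mathcal E$, outside an event of probability $O(\exp(-n^{1/3}))$, the event $\mathcal G$ holds and the eigenvalues of $X$ in $\{|z|\le t^3\}$ are the zeros of $\det(G+Y(z))$, with multiplicity.
\end{itemize}
\end{proposition}

The proofs have three ingredients.
\begin{itemize}
\item We observe $X$ through Gaussian noise of variance $t/n$. Given the observation, $X$ is Gaussian up to an error of operator norm $O(t^{3/2})$. This error is far larger than the singular value spacing $1/n$, but it is small enough to carry \eqref{bulk} down to polynomially small scales and to produce the pencil (Section \ref{sec:red}).
\item A random Schur complement reduces the dimension of a pencil by a large factor. It nearly preserves $q$, and it increases $\beta$ by only a constant factor. After boundedly many steps the dimension is small enough that $G$ is Gaussian in total variation (Section \ref{sec:pencil}).
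\item For Gaussian $G$, the orthogonality relations of the unitary group show that the limit does not depend on the pencil (Section \ref{sec:gauss}).
\end{itemize}

Several of these ideas have earlier forms. Conditioning on a noisy observation is a single step of Eldan's stochastic localization \cite{Eld}. Tao and Vu \cite{TV2} reduced the least singular value problem to a small, nearly Gaussian matrix. Determinants of matrix-valued Gaussian analytic functions were studied by Krishnapur \cite{Kr}, and Nonnenmacher and Vogel \cite{NV} obtained them from Schur complements of randomly perturbed operators. We use no local law and no formula for correlation functions, apart from Ginibre's.

\section{Proof of Theorem \ref{thm:main}}

We assume Theorem \ref{thm:pencil} and Proposition \ref{prop:red}. The constructions for different $t$ can be placed on one probability space by making them conditionally independent given $X$. In this section $\lambda_j$ denotes the eigenvalues of $X$.

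Fix $t$ and let $\beta=t^{1/20}$. We may take $t_1$ as small as we wish. Work on $\mathcal G$ and put $T=Y'(0)$. Cauchy's estimates give
$$\|T\|\le\sqrt J\,t^{-3},\qquad \|Y(z)-zT\|_2\le2J|z|^2t^{-6}\quad(|z|\le t^3/2).$$
Hence $t^2\le\rho^{(t)}\le t^{-6}$. Also $\|T\|_2\ge Jt$. For $r\le t^{10}$, the pencil $\zeta\mapsto Y(r\zeta)$ on any fixed disk therefore satisfies
\begin{equation}\label{params}
q=n\rho^{(t)}r^2,\qquad p\lesssim rt^{-3}\le t^7,\qquad e\lesssim rt^{-7}\le t^3,\qquad J/q\le(tr)^{-2}.
\end{equation}

Fix $f\in C_c^\infty(\C)$ and $D'\ge10$. Suppose that
\begin{equation}\label{window}
t^{D'}\le r\le t^{10},\qquad nr^2\ge t^{-3}.
\end{equation}
Then $q\ge t^{-1}\ge\beta^{-4}$, and we may apply Theorem \ref{thm:pencil}(i) conditionally on $\F$. On $\mathcal E$, outside an event of probability $O(t^c)$, it gives
\begin{equation}\label{count}
\sum_jf(\lambda_j/r)=\frac{n\rho^{(t)}r^2}\pi\Big(\int f+O(t^c)\Big).
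\end{equation}

If $n^{-1/100}\le t'\le t\le t_1$ and $t'\ge t^{6/5}$, then $r=t^{15}$ satisfies \eqref{window} with $D'=15$ for both $t$ and $t'$. So \eqref{count} gives $\rho^{(t')}/\rho^{(t)}=1+O(t^c)$. The errors and the exceptional probabilities are summable along the sequence $t,t^{6/5},t^{(6/5)^2},\dots$. Put $\tilde\rho_n:=\rho^{(n^{-1/100})}$. We conclude that for every $t\in[n^{-1/100},t_1]$,
\begin{equation}\label{chain}
\tilde\rho_n/\rho^{(t)}=1+O(t^c)\quad\text{with probability }1-O(t^c)-o(1).
\end{equation}
Taking $t$ fixed and small, we see that $\tilde\rho_n$ and $1/\tilde\rho_n$ are bounded in probability.

Now let $r_n$ be as in (i). Put $\delta=\min(1/100,\eps/2)$ and $t=\max(r_n^{1/10},n^{-\delta})$. Then $t\to0$, and \eqref{window} holds for $r=r_n$ with $D'=1/\delta$. We apply \eqref{count} and \eqref{chain} to smooth majorants and minorants of the indicator of the unit disk. This gives $N(r_n)/(n\tilde\rho_nr_n^2)\to1$ in probability. In particular $\rho_n/\tilde\rho_n\to1$. This proves (i) and the boundedness claims.

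Finally, take $t=n^{-1/100}$ and $r=(n\tilde\rho_n)^{-1/2}$. This radius is $\F$-measurable, and $r\le t^{10}$ on $\mathcal G$. By \eqref{params} we have $q=1$, and $J\le n=\beta^{-2000}$. Theorem \ref{thm:pencil}(ii), applied conditionally on $\F$, gives (ii) with $\tilde\rho_n$ in place of $\rho_n$. Since $\rho_n/\tilde\rho_n\to1$, the theorem follows. \qed

\section{Gaussian pencils}\label{sec:gauss}

\begin{proposition}\label{prop:gauss}
Let $Z$ be a standard Gaussian $J\times J$ matrix, with $J\to\infty$. Let $Y$ be deterministic pencils on a fixed disk $\{|\zeta|\le R_1\}$, with $q\to1$, $p\to0$ and $e\to0$. Then the zeros of $\det(Z+Y(\zeta))$ in the open disk converge to the restriction of the Ginibre process.
\end{proposition}

\begin{proof}
Write $Z=U\Sigma W^*$, where $U$ and $W$ are Haar unitary, $\Sigma=\operatorname{diag}(\sigma_j)$, and the three are independent. Put $a_j=(J\sigma_j^2)^{-1}$, with $a_j=0$ for $j>J$. By Lemma \ref{lem:small}, $\sup_jj^2a_j$ is bounded in probability. Passing to a subsequence, we may assume that $(a_j)$ converges in distribution.

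We show that the function
$$\mathcal D(\zeta):=\frac{\det(Z+Y(\zeta))}{\det Z}=\sum_{m\ge0}\mathcal D_m(\zeta),\qquad \mathcal D_m=\tr\big(\wedge^m\Sigma^{-1}\cdot\wedge^m(U^*YW)\big),$$
has a limit in distribution that does not depend on $Y$. We condition on $\Sigma$ and assume that $a_j\le C_0j^{-2}$ for all $j$.

The representation $\wedge^m$ of the unitary group is irreducible. By Schur's orthogonality relations, any operators $A,B$ on $\wedge^m\C^J$ satisfy
\begin{equation}\label{schur}
\E\big|\tr(A\cdot\wedge^mU^*\cdot B\cdot\wedge^mW)\big|^2=\binom Jm^{-2}\|A\|_2^2\|B\|_2^2 .
\end{equation}
Let $\mathsf e_m$ be the $m$th elementary symmetric function. Then $\|\wedge^m\Sigma^{-1}\|_2^2=J^m\mathsf e_m(a)$, and
$$\mathsf e_m(a)\le m^{-2m}\prod_j(1+m^2a_j)\le(C/m^2)^m .$$
Also $\|\wedge^mY\|_2^2\le\|Y\|_2^{2m}/m!\le(CJ)^m/m!$, and $\binom Jm\ge(J/m)^m$. Thus $\E|\mathcal D_m(\zeta)|^2\le C^m/m!$, uniformly in $\zeta$ and $J$. It therefore suffices to find the joint limit of finitely many $\mathcal D_m$.

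Fix $m$. Comparing tensor powers, we have
$$\|\wedge^mY(\zeta)-\wedge^m(\zeta T)\|_2=o(J^{m/2}).$$
By \eqref{schur}, replacing $Y(\zeta)$ by $\zeta T$ changes $\mathcal D_m$ by $o(1)$ in mean square. Next we set all but the first $K$ diagonal entries of $\Sigma^{-1}$ to zero. By \eqref{schur} again, this changes $\mathcal D_m$ by $O(1/K)$ in mean square. What remains is
\begin{equation}\label{trunc}
\zeta^m\sum_{I\subset\{1,\dots,K\},\ |I|=m}\ \prod_{j\in I}\sqrt{a_j}\ \det\big(\sqrt J\,U^*TW\big)_{I,I}.
\end{equation}

The upper left $K\times K$ corner of $\sqrt J\,U^*TW$ converges to a standard Gaussian matrix. To see this, write the first $K$ columns of $U$ and $W$ as $\Gamma_i(\Gamma_i^*\Gamma_i)^{-1/2}$, $i=1,2$, with independent standard Gaussian $J\times K$ matrices $\Gamma_i$. We have $\Gamma_i^*\Gamma_i/J\to I$. Given $\Gamma_2$, the matrix $\Gamma_1^*T\Gamma_2/\sqrt J$ has iid Gaussian rows with covariance $\Gamma_2^*T^*T\Gamma_2/J$. This covariance has mean $qI$, and its entries have variance at most $\|T\|^2\|T\|_2^2/J^2=o(1)$.

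So the limit of \eqref{trunc} does not depend on $Y$. All our bounds are uniform in $\zeta$. Hence $\mathcal D$ converges in distribution in $L^2$ of the disk, and therefore locally uniformly, to a random holomorphic function whose law does not depend on $Y$. This function equals $1$ at the origin, so the zeros converge by Hurwitz's theorem. The pencil $Y(\zeta)=-\zeta I$ satisfies the hypotheses, and its zeros are the eigenvalues of $Z$. This identifies the limit.
\end{proof}

\section{Proof of Theorem \ref{thm:pencil}}\label{sec:pencil}

\subsection{One step}

\begin{lemma}[Reduction of dimension]\label{lem:step}
Fix $R_0\ge2$, let $\Lambda$ be large, and suppose that $k:=\lfloor J/\Lambda\rfloor\ge\Lambda^9$. Let $G$ be $\beta$-Ginibre. Let $Y$ be a deterministic pencil on $\{|\zeta|\le R_0\}$, and suppose that $\beta,p\le\Lambda^{-3}$ and $e\le1$.

Then there are a $\sigma$-algebra $\hat\F$, a random $k\times k$ matrix $\hat G$, and an $\hat\F$-measurable pencil $\hat Y$ on $\{|\zeta|\le R_0/2\}$, such that the following hold on an $\hat\F$-measurable event of probability $1-O(\Lambda^{-1})$. The functions $\det(G+Y)$ and $\det(\hat G+\hat Y)$ have the same zeros in the smaller disk. The matrix $\hat G$ is $C\beta$-Ginibre conditionally on $\hat\F$. The parameters of $\hat Y$ satisfy
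$$\hat q=(1+O(\Lambda^{-1/2}))q,\qquad \hat p\lesssim p+\sqrt{q/k},\qquad \hat e\lesssim e+\Lambda^{-1/2}.$$
\end{lemma}

\begin{proof}
\emph{The Schur complement.} Let $O$ be an independent Haar unitary matrix. Let $G_b$ and $G_a$ be the first $J-k$ and the last $k$ rows of $OG$. Define $Y_b,Y_a$ from $OY$ in the same way. Let $W$ and $W_\perp$ be isometries onto $\ker G_b$ and its orthogonal complement, chosen as functions of $G_b$. Put
$$\hat\F=\sigma(O,G_b,G_aW_\perp),\qquad \hat G=G_aW,$$
$$\hat Y=Y_aW-(G_a+Y_a)W_\perp\big((G_b+Y_b)W_\perp\big)^{-1}Y_bW .$$
Then $\hat G+\hat Y$ is a Schur complement of $O(G+Y)(W_\perp,W)$.

By Lemma \ref{lem:basic}(b,d), we can couple $G$ with a standard Gaussian matrix $Z$, independently of $O$, so that with probability $1-O(e^{-J})$,
$$\|G-Z\|\lesssim\beta\sqrt J,\qquad\|G\|+\|Z\|\lesssim\sqrt J .$$
Let $Z_b,Z_a$ be the corresponding blocks of $OZ$. By Lemma \ref{lem:small}, with probability $1-O(e^{-k})$ we have $\|G_b^+\|,\|Z_b^+\|\lesssim\Lambda/\sqrt J$. Since $p\le\Lambda^{-3}$, the block $(G_b+Y_b)W_\perp$ is invertible throughout the disk. The statement about zeros follows.

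Define
$$K=(-G_aG_b^+,\ I_k),\qquad K_0=(-Z_aZ_b^+,\ I_k),$$
and let $P_0$ be the orthogonal projection onto $\ker Z_b$. Let $\|\cdot\|_*$ be either of our two norms. We have $\hat Y'(0)=KOTW$, and a Neumann expansion gives
\begin{equation}\label{lin}
\|\hat Y-KOYW\|_*\lesssim p\Lambda^2\|Y\|_*\le\Lambda^{-1}\|Y\|_* .
\end{equation}
Moreover $\|K\|\lesssim\Lambda$, $\|K-K_0\|\lesssim\beta\Lambda^2$ and $\|WW^*-P_0\|\lesssim\beta\Lambda$. So for every $B\in M_J(\C)$,
\begin{equation}\label{togauss}
\|KOBW\|_*=\|K_0OBP_0\|_*+O(\Lambda^{-1}\|B\|_*).
\end{equation}

\emph{The new parameters.} The matrix $OZ$ is standard Gaussian and independent of $O$. Multiplying it on the right by a unitary matrix fixes $K_0$ and rotates $P_0$. Hence $K_0$, $O$ and $P_0$ are independent, and $P_0$ is a uniformly random projection of rank $k$.

By the negative second moment identity \cite[Appendix A]{TV1}, $\|Z_b^+\|_2^2$ is the sum of the inverse squared distances from each row of $Z_b$ to the span of the other rows. Each squared distance has the Gamma$(k+1)$ law. Therefore
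$$\E\big|\,\|Z_b^+\|_2^2-(J-k)/k\big|\lesssim Jk^{-3/2}.$$
Given $Z_b$, the $k$ rows of $Z_aZ_b^+$ are iid Gaussian vectors. Using Markov's inequality and \eqref{gordon}, we find that with probability $1-O(k^{-1/4})$,
$$\|K_0\|_2^2=(1+O(k^{-1/4}))J,\qquad\|K_0\|\lesssim\sqrt\Lambda .$$
Condition on such a $K_0$ and apply Lemma \ref{lem:haar} with $S=(K_0K_0^*)^{1/2}$. For each deterministic $B$, with probability $1-O(e^{-c\sqrt k})$,
\begin{equation}\label{corner}
\begin{split}
\|K_0OBP_0\|&\lesssim\sqrt\Lambda\,\big(k\|B\|+\sqrt k\|B\|_2\big)/J,\\
\|K_0OBP_0\|_2&=(1+O(\Lambda^{-2}))\,\Lambda^{-1/2}\|B\|_2 .
\end{split}
\end{equation}
We apply this to $B=T$, to $B=Y(\zeta)$ and to $B=Y(\zeta)-\zeta T$, with $\zeta$ in a $\Lambda^{-2}$-net of the smaller disk. Cauchy's estimates extend the resulting upper bounds to the whole smaller disk. Recall that $\|Y\|\le p\sqrt J$ and $\|Y\|_2\lesssim\|T\|_2=\sqrt{qJ}$. Then \eqref{lin}, \eqref{togauss} and \eqref{corner} give the three bounds on $\hat q,\hat p,\hat e$.

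\emph{The new law.} By Lemma \ref{lem:basic}(a), $\hat G$ is $\beta^2$-Gaussian given $\hat\F$. It remains to bound its conditional mean. Let $m_a$ be the last $k$ rows of $O\,\E G$. By Lemma \ref{lem:basic}(c,d), with probability $1-O(e^{-k})$,
$$\|\E(G_a\mid O,G_b)-m_a\|\lesssim\beta^2\sqrt J,\qquad\|\E(\hat G\mid\hat\F)-\E(\hat G\mid O,G_b)\|\lesssim\beta^2\sqrt k .$$
Since $O$ and $P_0$ are independent, Lemma \ref{lem:haar} gives $\|m_aP_0\|\lesssim\beta\sqrt k$ with probability $1-O(e^{-c\sqrt k})$. Hence
$$\|\E(\hat G\mid\hat\F)\|\lesssim\beta\sqrt k+\beta^2\Lambda\sqrt J\lesssim\beta\sqrt k .$$

The inequalities that we need, namely those for $\|G_b^+\|$, $\hat q$, $\hat p$, $\hat e$ and $\|\E(\hat G\mid\hat\F)\|$, define an $\hat\F$-measurable event. We have shown that it has probability $1-O(\Lambda^{-1})$.
\end{proof}

\subsection{Iteration}

Put $\Lambda=\beta^{-1/100}$. Since $q\le\|T\|^2\le\beta^2J$, we have $J\ge q\Lambda^{200}$. We apply Lemma \ref{lem:step} repeatedly, each time conditionally on the previous steps, until the dimension is at most $q\Lambda^{11}$. This takes at most $100D+1$ steps, so $R_0=2^{100D+2}R_1$ is large enough. Every dimension that occurs is at least $q\Lambda^{10}/2$. So the hypotheses of the lemma persist, and all constants stay bounded.

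With probability $1-O(\Lambda^{-1})$, we arrive at a $k\times k$ matrix and a pencil, which we again call $G$ and $Y$, with the same zeros in $\{|\zeta|\le R_1\}$ as before. The matrix $G$ is conditionally $C\beta$-Ginibre. With $q$ denoting the original parameter,
\begin{equation}\label{final}
\begin{gathered}
\tfrac12q\Lambda^{10}\le k\le q\Lambda^{11},\qquad p\lesssim\Lambda^{-5},\qquad e\lesssim\Lambda^{-1/2},\\
\|T\|_2^2/k=(1+O(\Lambda^{-1/2}))q .
\end{gathered}
\end{equation}
From now on we condition on all the steps.

\subsection{The microscopic scale}

If $q=1$, then $\beta k\le\Lambda^{-89}$. By Lemma \ref{lem:basic}(e), $G$ is within $o(1)$ of a standard Gaussian matrix in total variation. Part (ii) now follows from \eqref{final} and Proposition \ref{prop:gauss}.

\subsection{The larger scales}

Let $q\ge\beta^{-4}$. Fix $\zeta$ with $|\zeta|\le R_1$, and put $y=Y(\zeta)/\sqrt k$ and $\eta=\sqrt\beta=\Lambda^{-50}$. By \eqref{final},
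$$\|y\|\lesssim\Lambda^{-5},\qquad\|y\|_2^2=q|\zeta|^2+O(q\Lambda^{-1/2}).$$

Couple $G$ with a standard Gaussian matrix $Z$ so that $\E\|G-Z\|\lesssim\beta\sqrt k$. The function $\sigma\mapsto\log(\sigma^2+\eta^2)$ is $\eta^{-1}$-Lipschitz. Together with \eqref{logreg}, this gives
$$\E\big|\Phi_0(G/\sqrt k+y)-\Phi_\eta(Z/\sqrt k+y)\big|\lesssim k\eta+k\beta/\eta\lesssim q\Lambda^{-39}.$$
By the Gaussian Poincar\'e inequality, $\Phi_\eta(Z/\sqrt k+y)$ has standard deviation $O(1/\eta)$.

To compute its mean, apply Lemma \ref{lem:sub} with $a=sy$ and $v=1$, for $0\le s\le1$. We have $(w^2+\|y\|^2)^{-1}\le h(w)\le w^{-2}$, so \eqref{selfcons} forces $w=1+O(\Lambda^{-4})$. With $B=Z/\sqrt k+sy$, we get
\begin{align*}
\frac d{ds}\E\Phi_\eta(B)&=2\Re\tr\big(\E[B^*(BB^*+\eta^2)^{-1}]\,y\big)\\
&=2s\tr\big(y^*(s^2yy^*+w^2)^{-1}y\big)+O(\eta^{-4})\\
&=2s\|y\|_2^2+O(q\Lambda^{-4}).
\end{align*}
Here we used $\eta^{-4}=\beta^{-2}\le q\beta^2$. Integrating in $s$, we find a constant $b$, independent of $\zeta$, such that
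$$\E\Big|\log|\det(G+Y(\zeta))|^2-b-q|\zeta|^2\Big|\lesssim q\Lambda^{-1/2}.$$
Green's formula gives
$$\sum_jf(\zeta_j)=\frac1{4\pi}\int\Delta f(\zeta)\,\log|\det(G+Y(\zeta))|^2\,d^2\zeta .$$
Hence $\E|\sum_jf(\zeta_j)-\frac q\pi\int f|\lesssim q\Lambda^{-1/2}$, and part (i) follows from Markov's inequality. \qed

\section{Proof of Proposition \ref{prop:red}}\label{sec:red}

Throughout this section, $t$ is small and $t\ge n^{-1/100}$. We call an event \emph{negligible} if its intersection with $\{\|X_n\|\le R\}$ has probability $O(\exp(-n^{1/3}))$. We take $\eta_*\le\gamma$. Then $\sigma_1(X)\le1$ on $\mathcal E$, so $|z_n|\le R+1$ and $\|X\|\le2R+1$ there. From now on $\eta$ denotes a variable, and the number in \eqref{bulk} is called $\eta_0$.

\subsection{A noisy observation}

\begin{lemma}\label{lem:obs}
There are random matrices $A$ and $\tilde X$ such that $\{\tilde X\ne X\}$ is negligible and, conditionally on $A$, the matrix $\sqrt{n/t}\,\tilde X$ is $\alpha$-Gaussian with $\alpha=O(t)$.
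\end{lemma}

\begin{proof}
The conclusion is invariant under translation, so we argue with $X_n$. A $C^2$ function on a closed convex subset of a Hilbert space, with Hessian bounded by $L$, has an extension to the whole space whose gradient is $CL$-Lipschitz, where $C$ is absolute \cite{Wel,ALM}. Let $\tilde V$ be such an extension of $V_n|_\Omega$.

Let $A=X_n+\sqrt{t/n}\,Z$, with $Z$ an independent standard Gaussian matrix. Let $\pi_A$ be the probability measure with density proportional to
$$\exp\big(-n\|\cdot-A\|_2^2/t-n\tilde V\big).$$
After multiplication by $\sqrt{n/t}$, this law is $O(t)$-Gaussian. The conditional law of $X_n$ given $A$ is $\pi_A(\,\cdot\mid\Omega)$. Put $F(s)=\pi_A(\|\cdot\|\le s)$. It suffices to show that $F(R+1)\ge1-2e^{-cn}$ outside a negligible event, since we may then couple $X_n$ with a sample from $\pi_A$.

The event $\{F(R)<e^{-\sqrt n}F(R+1)\}$ is negligible, because on it $\P(\|X_n\|\le R\mid A)<e^{-\sqrt n}$. Suppose that it does not occur. Let $m$ be the median of $\|\cdot\|$ under $\pi_A$, and suppose that $m\ge R+\frac12$. By concentration, $F(R)\le Ce^{-cn(m-R)^2}$. The function $\log F$ is concave, by Pr\'ekopa's theorem. Therefore
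$$\log F(R+\tfrac12)-\log F(R)\ge\frac{\log F(m)-\log F(R)}{2(m-R)}\ge cn,$$
which is a contradiction. So $m<R+\frac12$, and concentration gives the claim.
\end{proof}

We apply this lemma once with a fixed small value of $t$, and use \eqref{wegner}. Outside a negligible event, this gives
\begin{equation}\label{upper}
g_X(\eta)\le C\qquad\text{for all }\eta\ge n^{-1/4}.
\end{equation}

Now apply the lemma with the given $t$. Put $a=\E(\tilde X\mid A)$ and $\xi=\sqrt{n/t}\,(\tilde X-a)$. We reveal most of the remaining randomness, as follows. Let $\tau=t^{1.1}$, let $Z'$ be an independent standard Gaussian matrix, and put
$$\xi_1=\sqrt{1-\tau/t}\;\xi+\sqrt{\tau/t}\;Z',\qquad\xi_2=\sqrt{\tau/t}\;\xi-\sqrt{1-\tau/t}\;Z'.$$
Given $A$, the pair $(\xi_1,\xi_2)$ is centered and $\alpha$-Gaussian, and
$$\tilde X=a+\sqrt{(t-\tau)/n}\;\xi_1+\sqrt{\tau/n}\;\xi_2 .$$
Let $\F_0=\sigma(A,\xi_1)$ and $M=\E(\tilde X\mid\F_0)$. Conditionally on $\F_0$, the matrix $\sqrt{n/\tau}\,\tilde X$ is $\alpha$-Gaussian.

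By Lemma \ref{lem:basic}(b--d), there are standard Gaussian matrices $Z_1,Z_2$, each independent of $A$, such that outside a negligible event,
\begin{equation}\label{approx}
\big\|X-a-\sqrt{t/n}\,Z_1\big\|+\big\|M-a-\sqrt{(t-\tau)/n}\,Z_2\big\|\lesssim t^{3/2}.
\end{equation}

\subsection{Propagation of the bulk condition}

\begin{lemma}\label{lem:prop}
Let $t^{1.4}\le\eta\le t^{1.2}$. Outside a negligible event, if $g_X(t^{1.2})\ge\gamma/2$, then $g_X(\eta)$ and $g_M(\eta)$ both equal $(1+O(t^{0.1}))\,g_X(t^{1.2})$.
\end{lemma}

\begin{proof}
Condition on $A$. Let $\bar g(v,\eta)$ be the expectation of $g_{a+\sqrt{v/n}\,Z}(\eta)$ over a standard Gaussian $Z$. A perturbation of operator norm $\eps\le\eta$ changes $g(\eta)$ by a factor $1+O(\eps/\eta)$. By \eqref{approx} and the concentration bound in Lemma \ref{lem:sub}, for each $\eta\in[t^{1.4},1]$, outside a negligible event,
\begin{equation}\label{gapprox}
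\begin{split}
g_X(\eta)&=(1+O(t^{0.1}))\,\bar g(t,\eta)+O(n^{-1/4}),\\
g_M(\eta)&=(1+O(t^{0.1}))\,\bar g(t-\tau,\eta)+O(n^{-1/4}).
\end{split}
\end{equation}
Put $H(s)=\langle(aa^*+s)^{-1}\rangle$ and $w(v,\eta)=\eta+v\bar g(v,\eta)$. For $v\in\{t,t-\tau\}$, equation \eqref{selfcons} reads
\begin{equation}\label{Heq}
H(w^2)=\frac1v\Big(1-\frac\eta w\Big)+O(n^{-0.9}).
\end{equation}

Let $w_1=w(t,t^{1.2})$ and $s_1=w_1^2$. By the hypothesis, \eqref{upper} and \eqref{gapprox}, we have $w_1\asymp t$. Thus $H(s_1)=(1+O(t^{0.2}))/t$.

Next let $K$ be a large constant, and put $s_2=w(t,Kt)^2$. By \eqref{upper}, \eqref{gapprox} and \eqref{Heq}, we have $s_2\lesssim t^2$ and $H(s_2)\le C/(Kt)\le1/(4t)$. The function $H$ is convex and decreasing, and $H(\frac32s_1)\ge\frac23H(s_1)$. It follows that $s_2>\frac32s_1$, and that
\begin{equation}\label{slope}
-H'(s)\ge\frac{H(\frac32s_1)-H(s_2)}{s_2}\gtrsim\frac1{ts_1}\qquad(0<s\le\tfrac32s_1).
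\end{equation}

Now let $w=w(v,\eta)$, with $v\in\{t,t-\tau\}$ and $t^{1.4}\le\eta\le t^{1.2}$. By \eqref{Heq}, $H(w^2)\le(1+O(t^{0.1}))/t$. So \eqref{slope} gives $w\ge(1-O(t^{0.1}))w_1$. Hence $\eta/w=O(t^{0.2})$, and \eqref{Heq} now gives $H(w^2)=(1+O(t^{0.1}))/t$. Using \eqref{slope} again, we get $w=(1+O(t^{0.1}))w_1$. Since $\bar g=(w-\eta)/v$, the claim follows from \eqref{gapprox}.
\end{proof}

We apply the lemma successively with $t^{1.2}=\eta_0,\eta_0^{7/6},\eta_0^{(7/6)^2},\dots$. There are $O(\log\log n)$ steps. The product of the factors $1-O(t^{0.1})$ is at least $1/2$, provided that $\eta_*$ is small enough in terms of $L,R,\gamma$. So for each $t$ with $n^{-1/100}\le t\le\eta_0^{5/6}$, we have $g_X(t^{1.2})\ge\gamma/2$ on $\mathcal E$, outside an event of probability $O(\exp(-n^{1/3}))$. (The failure probabilities in the individual steps are in fact $O(\exp(-\sqrt n))$.)

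In the rest of the section we work on $\mathcal E$ and discard negligible events without comment. By Lemma \ref{lem:prop} and \eqref{upper}, for a large constant $K$ we have
$$g_M(t^{1.3})\ge\gamma/4,\qquad g_M(Kt^{1.3})\le C,$$
where $C$ does not depend on $K$. The singular values of $M$ above $Kt^{1.3}$ contribute at most $\frac2Kg_M(Kt^{1.3})\le\gamma/8$ to $g_M(t^{1.3})$. Each of the other singular values contributes at most $1/(nt^{1.3})$. Therefore
\begin{equation}\label{many}
\sigma_J(M)\le Kt^{1.3},\qquad\text{where }J:=\lfloor\gamma nt^{1.3}/8\rfloor .
\end{equation}

\subsection{Construction of the pencil}

Choose an $\F_0$-measurable unitary matrix $O$ whose last $J$ rows are the adjoints of the left singular vectors of $M$ for its $J$ smallest singular values. Write
$$\sqrt{n/\tau}\;O(\tilde X-z)=\begin{pmatrix}B-zE_b\\ S-zE_a\end{pmatrix},$$
where the lower block has $J$ rows, and $E_b,E_a$ are the row blocks of $\sqrt{n/\tau}\,O$. Given $\F_0$, the pair $(B,S)$ is $\alpha$-Gaussian. By \eqref{many} and Lemma \ref{lem:basic}(d),
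\begin{equation}\label{Smean}
\|\E(S\mid\F_0)\|\lesssim\sqrt{n/\tau}\;t^{1.3}\lesssim t^{0.1}\sqrt J,\qquad\|S\|\lesssim\sqrt n .
\end{equation}
By Lemma \ref{lem:small}, $\|B^+\|\lesssim\sqrt n/J$. Hence $\|B^+E_b\|\lesssim t^{-1.85}$, and so $\|B^+E_b\|\le t^{-2}$.

Let $Q_0$ be an isometry onto $\ker B$, chosen as a function of $B$. For $|z|\le t^3$, put
$$Q(z)=(I-zB^+E_b)^{-1}Q_0 .$$
We have $B-zE_b=B(I-zB^+E_b)$. So multiplying our block matrix on the right by the invertible matrix $(I-zB^+E_b)^{-1}(B^+,Q_0)$ makes it block triangular, with diagonal blocks $I$ and $(S-zE_a)Q(z)$. The second block equals $G+Y(z)$, where
$$G:=SQ_0,\qquad Y(z):=S(Q(z)-Q_0)-zE_aQ(z).$$
Thus the eigenvalues of $\tilde X$ in the disk are the zeros of $\det(G+Y(z))$.

The range of $Q(z)-Q_0$ is orthogonal to that of $Q_0$. Hence $Y$ is measurable with respect to
$$\F:=\sigma\big(\F_0,\ B,\ S(I-Q_0Q_0^*)\big).$$
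Let $\mathcal G\in\F$ be the event that $\|B^+E_b\|\le t^{-2}$ and that the properties in Proposition \ref{prop:red}(a) hold. It remains to verify these properties.

\emph{The law of $G$.} Given $\F$, the matrix $G$ is $\alpha$-Gaussian, and $\alpha\le t^{1/10}$. By Lemma \ref{lem:basic}(c,d),
$$\|\E(S\mid\F_0,B)-\E(S\mid\F_0)\|\lesssim\alpha\sqrt n\lesssim t^{0.35}\sqrt J,$$
$$\|\E(G\mid\F)-\E(G\mid\F_0,B)\|\lesssim\alpha\sqrt J .$$
Together with \eqref{Smean}, this gives $\|\E(G\mid\F)\|\lesssim t^{0.1}\sqrt J$. So $G$ is $t^{1/20}$-Ginibre when $t$ is small.

\emph{The size of $Y$.} We have $\|Q(z)-Q_0\|\le2|z|t^{-2}$. Hence
$$\|Y(z)\|\lesssim|z|\sqrt n\,t^{-2}\lesssim|z|\,t^{-2.65}\sqrt J ,$$
and so $\|Y(z)\|\le\sqrt J$ for $|z|\le t^3$.

\emph{The size of $T=Y'(0)$.} We have $T=SQ_1-E_aQ_0$, where $Q_1=B^+E_bQ_0$. Put $c_1=\frac12(2R+1)^{-2}$.

Suppose first that $\|Q_1\|_2^2\ge c_1J$. Given $\F_0$ and $B$, the quantity $\|T\|_2$ is a $\|Q_1\|_2$-Lipschitz function of $S$. Its mean square is at least $cJ\|Q_1\|_2^2$, by the covariance bound in Lemma \ref{lem:basic}(a). By concentration, $\|T\|_2^2\gtrsim J^2$ with probability $1-O(e^{-cJ})$.

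Suppose now that $\|Q_1\|_2^2<c_1J$. Since $BQ_1=E_bQ_0$ and $\|B\|\le(2R+1)\sqrt{n/\tau}$, we have $\|E_bQ_0\|_2^2\le nJ/(2\tau)$. Therefore $\|E_aQ_0\|_2^2\ge nJ/(2\tau)$. On the other hand, $\|SQ_1\|_2^2\lesssim nJ$. So again $\|T\|_2^2\gtrsim J^2$.

In both cases $\rho^{(t)}\gtrsim J/n\gtrsim t^{1.3}$, and so $\rho^{(t)}\ge t^2$. This completes the proof. \qed

\section{Proof of the corollaries}

\subsection{Proof of Corollary \ref{cor:brown}}

Apply Lemma \ref{lem:obs} with $z_n=0$ and a fixed small $t$. Then $\tilde X=X_n$ with probability $1-o(1)$. By \eqref{logreg},
$$\E(\Phi_\eta-\Phi_0)(\tilde X-z)\lesssim n\eta,$$
uniformly in $z$. For fixed $\eta$, convergence of $*$-moments and the bound on $\|X_n\|$ give
$$\tfrac1n\Phi_\eta(X_n-z)\to\langle\log((x-z)(x-z)^*+\eta^2)\rangle$$
in probability, locally uniformly in $z$. We integrate against $\Delta f/4\pi$ for a test function $f$, and then let $\eta\to0$. This shows that the ESD converges to $\mu_x$.

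Now suppose that $\limsup_{\eta\to0}g_{x-z}(\eta)>2\gamma>0$. Then \eqref{bulk} holds for some $\eta\le\eta_*$. Put $m(r)=r^{-2}\mu_x(\{|w-z|\le r\})$, and consider only radii whose circles carry no mass. If $r_n\to0$ slowly enough, then $N(r_n)/(nr_n^2)-m(r_n)\to0$ in probability. By Theorem \ref{thm:main}(i), $m(r_n)/\rho_n\to1$.

Any two sequences of radii tending to zero can be slowed down together by repeating their terms. So $m(r)/m(r')\to1$ as $r,r'\to0$. Hence $m(r)$ has a limit $\rho(z)\in(0,\infty)$, and $\rho_n\to\rho(z)$ in probability. By monotonicity, the restriction on the radii can be dropped. The claim now follows from Theorem \ref{thm:main}(ii). \qed

\subsection{Proof of Corollary \ref{cor:pert}}

The matrix $\sqrt nX_n$ is $\eps$-Gaussian. By Lemma \ref{lem:basic}(b,d), with probability $1-o(1)$,
$$\|X_n-M_n-Z/\sqrt n\|\le C\eps$$
for a standard Gaussian matrix $Z$. In particular, $X_n$ is $(3,R+3)$-smooth when $\eps$ is small.

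Let $\gamma=\sqrt\kappa/8$, and let $\eta=\min(\eta_*,\sqrt\kappa/2,1)$. Apply Lemma \ref{lem:sub} with $a=M_n-z_n$ and $v=1$. By \eqref{selfcons}, $h(w)\le1+o(1)$, so the hypothesis forces $w\ge\sqrt\kappa$. Thus $g_{a+Z/\sqrt n}(\eta)\ge\sqrt\kappa/2-o(1)$ with probability $1-o(1)$. If $\eps$ is small compared with $\eta$, then \eqref{bulk} follows. \qed

\appendix

\section{Nearly Gaussian vectors}\label{app:A}

All constants in this appendix are absolute, except where they depend on a constant in the hypothesis.

\begin{lemma}\label{lem:basic}
Let $\xi\in\C^N$ be $\alpha$-Gaussian.
\begin{itemize}
\item[(a)] Its density is at most $1$, and its covariance is at least $cI$. Translates, unitary images and orthogonal projections of $\xi$ onto complex subspaces are $\alpha$-Gaussian. If $\xi=(\xi_1,\xi_2)$, then $\xi_1$ is $\alpha$-Gaussian given $\xi_2$.
\item[(b)] One can write $\xi=\E\xi+Z+\psi(Z)$, where $Z$ is standard Gaussian, $\psi$ is $\alpha$-Lipschitz and $\E\psi(Z)=0$. In particular, $\xi$ satisfies the Poincar\'e inequality and Gaussian concentration for Lipschitz functions, with absolute constants.
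\item[(c)] If $\xi=(\xi_1,\xi_2)$, then $\E(\xi_1\mid\xi_2)$ is a $C\alpha$-Lipschitz function of $\xi_2$.
\item[(d)] Let $F$ be a $K$-Lipschitz map into the $m\times m'$ matrices. Then $\|F(\xi)-\E F(\xi)\|\le CK\sqrt{m+m'}$ with probability at least $1-e^{-m-m'}$. The same bound holds in expectation.
\item[(e)] The total variation distance from $\xi$ to a standard Gaussian vector is $O(|\E\xi|+\alpha\sqrt N)$.
\end{itemize}
\end{lemma}

\begin{proof}
The Hessian of the negative log-density lies between $2(1-\alpha)$ and $2(1+\alpha)$. These bounds pass to conditional laws. They also pass to marginals: the lower bound by Pr\'ekopa's theorem, and the upper bound by H\"older's inequality. Expanding about the mode bounds the density by $((1+\alpha)/\pi)^N\le1$. The covariance bound is the Cram\'er--Rao inequality. This proves (a).

Caffarelli's theorem \cite{Caf} (see also \cite{CP}) states that the Brenier map from $e^{-U_1}$ to $e^{-U_2}$ is $\sqrt{b_1/b_2}$-Lipschitz whenever $\nabla^2U_1\le b_1$ and $\nabla^2U_2\ge b_2>0$. Apply this to the Brenier map from $Z$ to $\xi$ and to its inverse. The derivative of this map is symmetric, and its spectrum lies in $[(1+\alpha)^{-1/2},(1-\alpha)^{-1/2}]\subset[1-\alpha,1+\alpha]$. This proves (b).

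The derivative of $\E(\xi_1\mid\xi_2)$ is minus the conditional covariance of $\xi_1$ and $\nabla_2W$. So (c) follows from the Cauchy--Schwarz and Poincar\'e inequalities.

For (d), apply concentration to $u^*F(\xi)v$, with $u$ and $v$ in $1/4$-nets of the unit spheres.

For (e), we have $\E\nabla W=-2\E\xi$, and $\E|\nabla W-\E\nabla W|^2\lesssim\alpha^2N$ by the Poincar\'e inequality. The claim follows from the Gaussian logarithmic Sobolev inequality and Pinsker's inequality.
\end{proof}

The next lemma extends an estimate of Szarek \cite{Sz} to our class. The proof uses the random test vector of Sankar, Spielman and Teng \cite{SST}.

\begin{lemma}[Small singular values]\label{lem:small}
Let $\xi$ be an $\alpha$-Gaussian $m\times N$ matrix with $m\le N$, and put $d=N-m+1$. Then
$$\P\big(\sigma_1(\xi)\le\eps d/\sqrt N\big)\le(C\eps)^{2d}.$$
If $m=N$, then $\P(\sigma_j(\xi)\le\eps j/\sqrt N)\le(C\eps)^{2j}$ for every $j$. Moreover, in this case,
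\begin{gather}
\P\big(g_{\xi/\sqrt N}(\eta)\le C\text{ for all }\eta\ge N^{-1/2}\big)\ge1-Ce^{-\sqrt N},\label{wegner}\\
\E(\Phi_\eta-\Phi_0)(\xi/\sqrt N)\le CN\eta\qquad(\eta>0).\label{logreg}
\end{gather}
\end{lemma}

\begin{proof}
For a unit vector $u$, the quantity $(u^*(\xi\xi^*)^{-1}u)^{-1}$ is the squared distance from $u^*\xi$ to the span of the vectors $v^*\xi$ with $v\perp u$. Given the latter vectors, it is the squared norm of a vector in $\C^d$ whose density is at most $1$. So it is at most $2\eps^2d$ with probability at most $(2\pi\eps^2d)^d/d!\le(C\eps)^{2d}$.

Now choose $u$ uniformly at random. Its squared overlap with the left singular vector for $\sigma_1$ is at least $d/(2N)$ with probability $(1-\frac d{2N})^{m-1}\ge e^{-d}$. If this happens and $\sigma_1\le\eps d/\sqrt N$, then $u^*(\xi\xi^*)^{-1}u\ge(2\eps^2d)^{-1}$. This proves the first bound. The second follows by deleting $j-1$ rows and using interlacing.

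Thus, with the probability stated in \eqref{wegner}, we have $\sigma_j(\xi/\sqrt N)\ge cj/N$ for all $j\ge\sqrt N$. Summing over $j$ gives \eqref{wegner}.

For \eqref{logreg}, write $\sigma_j=\sigma_j(\xi/\sqrt N)$, so that $(\Phi_\eta-\Phi_0)(\xi/\sqrt N)=\sum_j\log(1+\eta^2/\sigma_j^2)$. We have $\log(1+y^2)\lesssim\min(y^{1/2},y^{3/2})$, and $\E\sigma_j^{-\theta}\lesssim(N/j)^\theta$ for $\theta\in\{1/2,3/2\}$. Use the first exponent for $j\le N\eta$ and the second for $j>N\eta$.
\end{proof}

We also recall a consequence of Chevet's inequality and Gaussian concentration \cite{Ver}. If $\Gamma$ is a standard Gaussian matrix with $k$ rows and $B$ is deterministic, then
\begin{equation}\label{gordon}
\P\big(\|\Gamma B\|\le C(\sqrt k\|B\|+\|B\|_2)\big)\ge1-e^{-k}.
\end{equation}

\begin{lemma}[Random corners]\label{lem:haar}
Let $k\le J/100$, and let $U,W$ be independent Haar distributed $J\times k$ isometries. Let $B\in M_J(\C)$, and let $S\in M_k(\C)$ satisfy $\|S\|\lesssim\|S\|_2/\sqrt k$. Then with probability $1-O(e^{-c\sqrt k})$,
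$$\|U^*BW\|\lesssim\frac{k\|B\|+\sqrt k\|B\|_2}J,\qquad\|SU^*BW\|_2=(1+O(k^{-1/4}))\frac{\sqrt k\,\|S\|_2\|B\|_2}J .$$
\end{lemma}

\begin{proof}
Write $U$ and $W$ in the form $\Gamma(\Gamma^*\Gamma)^{-1/2}$, with $\Gamma$ standard Gaussian. With probability $1-O(e^{-cJ})$ we have $\|(\Gamma^*\Gamma)^{-1/2}\|\le2/\sqrt J$. The first bound then follows from two applications of \eqref{gordon}, together with $\|B\Gamma\|_2\lesssim\sqrt k\|B\|_2$.

A $K$-Lipschitz function on the unitary group has subgaussian fluctuations of size $K/\sqrt J$ \cite{Mec}. The function $W\mapsto\|BW\|_2$ is $\|B\|_2$-Lipschitz, with mean square $k\|B\|_2^2/J$. Given $B_1=BW$, the function $U\mapsto\|SU^*B_1\|_2$ is $\|S\|\|B_1\|_2$-Lipschitz, with mean square $\|S\|_2^2\|B_1\|_2^2/J$. In both cases the relative fluctuations have size $O(k^{-1/2})$. The second bound follows.
\end{proof}

\section{A subordination estimate}

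The following is a quantitative Gaussian case of the equation of Dozier and Silverstein \cite{DS}. The proof is the usual integration by parts, as in \cite{HT}. For a square matrix $B$, put
$$\mathcal R_B(\eta)=\begin{pmatrix}-i\eta&B\\B^*&-i\eta\end{pmatrix}^{-1}.$$
Both diagonal blocks of $\mathcal R_B(\eta)$ have normalized trace $ig_B(\eta)$. Its lower left block is $B^*(BB^*+\eta^2)^{-1}$.

\begin{lemma}\label{lem:sub}
Let $a\in M_N(\C)$ and $0<v,\eta\le1$. Let $B=a+\sqrt{v/N}\,Z$, with $Z$ standard Gaussian, and put $w=\eta+v\,\E g_B(\eta)$. Then
$$\P\big(|g_B(\eta)-\E g_B(\eta)|\ge s\big)\le2e^{-cN^2\eta^4s^2},\qquad\|\E\mathcal R_B(\eta)-\mathcal R_a(w)\|\le\frac C{N\eta^4}.$$
In particular, with $h(w)=\langle(aa^*+w^2)^{-1}\rangle$,
\begin{equation}\label{selfcons}
h(w)=\frac1v\Big(1-\frac\eta w\Big)+O\Big(\frac1{N\eta^5}\Big).
\end{equation}
\end{lemma}

\begin{proof}
The quantity $g=g_B(\eta)$ is a $C/(N\eta^2)$-Lipschitz function of $Z$. This gives the first claim.

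Let $\mathcal R=\mathcal R_B(\eta)$, and let $\mathcal Z$ be the Hermitian block matrix with off-diagonal blocks $B-a$ and $(B-a)^*$. Gaussian integration by parts gives $\E\mathcal Z\mathcal R=-iv\,\E g\mathcal R$. Taking expectations in the identity $(\mathcal R_a(\eta)^{-1}+\mathcal Z)\mathcal R=I$, we obtain
$$\mathcal R_a(w)^{-1}\,\E\mathcal R=I+iv\,\E\big[(g-\E g)\mathcal R\big].$$
The second claim follows, since $\|\mathcal R\|,\|\mathcal R_a(w)\|\le1/\eta$. Taking traces gives $(w-\eta)/v=wh(w)+O(N^{-1}\eta^{-4})$, which implies \eqref{selfcons}.
\end{proof}

\end{document}
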